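\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=14.5cm,textheight=22cm,hmarginratio=1:1,vmarginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\diff}{\mathrm{d}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Hp}{{\mathbb H}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Pop}{{\mathbf P}}
\newcommand{\Dop}{{\mathbf D}}
\newcommand{\Lop}{{\mathbf L}}
\newcommand{\Ordo}{\mathrm{O}}
\newcommand{\ordo}{\mathrm{o}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calG}{\mathcal{G}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
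\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ei}{Ei}

\begin{document}

\title{Conformal mappings and tail variance at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $C$ such that
\[
\int_0^{2\pi}\exp\Bigg\{\frac{|\log\psi'(R\e^{\imag\theta})|^2}
{\log\frac{R^2}{R^2-1}}\Bigg\}\frac{\diff\theta}{2\pi}\le C,\qquad R>1,
\]
for every conformal mapping $\psi$ of the class $\Sigma$. No larger multiple
of the exponent is admissible. This establishes Marshall's conjecture on the
asymptotic tail variance, together with its endpoint. By linearization,
Hedenmalm's exponential square estimate for Bergman projections of bounded
functions extends to the critical parameter $a=1$, which had been left open.
Another consequence is that the universal integral means spectrum for mappings
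with a $k$-quasiconformal extension obeys $\mathrm{B}(k,t)\le\frac14k^2|t|^2$
for all complex $t$ and all $0<k\le1$. For $k=1$ and $0<|t|<2$ we show that
the inequality is strict.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic notation}
The unit disk, the exterior disk and the upper half-plane are denoted by $\D$,
$\D_e$ and $\Hp$. We write $z=x+\imag y$ and $\diff A=\diff x\diff y$. The
Jacobian of a planar map $G$ is $J_G=|\partial G|^2-|\bar\partial G|^2$, and
$\Log$ is the principal logarithm. Unless we say otherwise, $C$ and $c$ are
positive absolute constants which may change from line to line.

The class $\Sigma$ consists of the univalent functions $\psi(z)=z+\Ordo(1)$ on
$\D_e$. For $0<k<1$, $\Sigma^{\langle k\rangle}$ is the subclass with a
$k$-quasiconformal extension to the plane, and
$\Sigma^{\langle1\rangle}:=\Sigma$. The logarithm $\log\psi'$ vanishes at
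infinity, and $(\psi')^t:=\exp(t\log\psi')$. Classically (see \cite{Dur},
p.~123),
\begin{equation}
|\log\psi'(R\e^{\imag\theta})|\le L(R):=\log\frac{R^2}{R^2-1},\qquad
\psi\in\Sigma,\quad R>1.
\label{eq-ptwise}
\end{equation}

\subsection{The Bergman projection of bounded functions and the main result}
For $\mu\in L^\infty(\D)$, put
\[
\Pop\mu(z):=\frac1\pi\int_\D\frac{\mu(w)\,\diff A(w)}{(1-z\bar w)^2},\qquad
I_\mu(a,r):=\int_0^{2\pi}\exp\Bigg\{a\frac{r^4|\Pop\mu(r\e^{\imag\theta})|^2}
{\log\frac1{1-r^2}}\Bigg\}\frac{\diff\theta}{2\pi}.
\]
Improving on an estimate of Makarov \cite{Mak}, Hedenmalm \cite{Hed1} showed
that $I_\mu(a,r)\le10(1-a)^{-3/2}$ when $|\mu|\le1$ and $0<a<1$, and that
there is no uniform bound when $a>1$. Two problems are left open in
\cite{Hed1}. One is the case $a=1$. The other is a conjecture of Marshall,
which says that for $a<1$ a uniform bound also holds for the nonlinear
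quantities $\log\psi'$, $\psi\in\Sigma$. The following theorem settles both.

\begin{thm}
There is an absolute constant $C$ such that for $0<k\le1$ and
$\psi\in\Sigma^{\langle k\rangle}$,
\[
\int_0^{2\pi}\exp\bigg\{\frac{|\log\psi'(R\e^{\imag\theta})|^2}{k^2L(R)}\bigg\}
\frac{\diff\theta}{2\pi}\le C,\qquad R>1.
\]
\label{thm-main}
\end{thm}

\begin{cor}
With the same constant, $I_\mu(1,r)\le C$ whenever
$\|\mu\|_{L^\infty(\D)}\le1$ and $0<r<1$. Hence $I_\mu(a,r)$ is uniformly
bounded if and only if $a\le1$.
\label{cor-bergman}
\end{cor}

Both proofs are completed in Section \ref{sec-return}. The corollary is to
Hedenmalm's theorem what the Chang--Marshall inequality \cite{CM} is to
Beurling's theorem on the Dirichlet integral.

\begin{rem}
(a) For $\psi(z)=z+1/z$, we have $|\log\psi'|\ge L(R)-C$ on an arc of length
$\e^{-L(R)}$. So for $k=1$ the exponent in Theorem \ref{thm-main} cannot be
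multiplied by any $a>1$.

\noindent(b) We do not determine the best value of $C$. For the
Chang--Marshall inequality, this was done by Frank and Ivanisvili \cite{FI}.
\end{rem}

\subsection{Application to the universal integral means spectrum}

\begin{cor}
For $0<k\le1$, $\psi\in\Sigma^{\langle k\rangle}$, $t\in\C$ and $R>1$,
\[
\int_0^{2\pi}\big|(\psi'(R\e^{\imag\theta}))^t\big|\frac{\diff\theta}{2\pi}\le
\begin{cases}
C\,\e^{k^2|t|^2L(R)/4},&k|t|\le2,\\
C\,\e^{(k|t|-1)L(R)},&k|t|\ge2.
\end{cases}
\]
\label{cor-means}
\end{cor}

Let $\mathrm{B}(k,t)$ be the supremum over $\Sigma^{\langle k\rangle}$ of the
growth exponents of these means, relative to $\e^{L(R)}$ as $R\to1^+$. Then
$\mathrm{B}(k,t)\le\frac14k^2|t|^2$. This removes the factor $(1+7k)^2$ from
the estimate in \cite{Hed1}, and extends to all complex $t$ a bound which
Prause and Smirnov \cite{PS} obtained for real $t\ge2/(1+\sqrt{1-k^2})$. For
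$k=1$ it is the upper bound in Binder's complex form of Kraetzer's conjecture.
The conjectured equality fails throughout $0<|t|<2$, and a quantitative form of
this failure is a step in the proof of Theorem \ref{thm-main}.

\begin{thm}
There are absolute constants $c,C,N>0$ such that for $\psi\in\Sigma$, complex
$t$ with $|t|<2$, and $R>1$,
\[
\int_0^{2\pi}\big|(\psi'(R\e^{\imag\theta}))^t\big|\frac{\diff\theta}{2\pi}\le
\frac{C\,\e^{\beta(t)L(R)}}{(2-|t|)^{N}},\qquad
\beta(t):=\frac{|t|^2}{4}\big(1-c(2-|t|)^N\big).
\]
\label{thm-gap}
\end{thm}

The exact value of $\mathrm{B}(1,t)$ for $0<|t|<2$ remains unknown.

\subsection{Comparison with earlier work}
Two preprints of OpenAI \cite{OA1}, \cite{OA2} prove Brennan's conjecture and
the strict inequality at $t=-1$. They compare the maxima and the saddles of the
potentials $y^\kappa/|F(z)-\xi|$, and convert the comparison into a signed area
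inequality for the map which sends a critical point $z$ to $\xi$. Binder,
Ivrii, Prause and Smirnov \cite{BIPS} shortened the argument and obtained the
bound $t^2/4$ for all real $t\in[-2,2]$; they also announce strict inequality
for real $0<|t|<2$. With the same method, Hedenmalm \cite{Hed3} showed that the
maximal asymptotic variance of conformal mappings is less than $1$. The
linearized version of that statement is in \cite{Hed2}, and Ivrii \cite{Ivr}
related it to $\mathrm{B}(k,t)$ for small $k$ and $t$.

We take the critical point map, the signed count and the integration by parts
from \cite{OA1} and \cite{BIPS}. Modifying the weight at a chosen scale, and
the observation that distinct critical values have distinct gradients in $\xi$,
appear in \cite{Hed3}. These works concern real exponents, which give no
control of $\arg\psi'$ in the tails. For nonreal $p$, the function
$|(F-\xi)^{-p}|$ is multivalued, and counting components of superlevel sets is
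no longer enough. Our substitute is a mountain pass which always lies on a
prescribed branch of the logarithm (Section \ref{sec-pass}); the proof is a
variant of Hopf's secant argument \cite{Hopf}. It yields a signed count for
complex exponents, and also for a Gaussian weight (Section \ref{sec-count}).
The first gives Theorem \ref{thm-gap} (Section \ref{sec-gap}). The second gives
the endpoint (Section \ref{sec-end}), because its leading error term vanishes
exactly where Theorem \ref{thm-gap} degenerates.

\section{Univalent functions in the half-plane}

\subsection{The class $\calU$}
Fix a small absolute constant $\rho>0$. Let $\calU$ be the class of functions
$F$ which are holomorphic and injective near $\bar\Hp\cup\{|z|\ge\rho\}$, with
$F(z)=z+\Ordo(1/z)$ at infinity. We write
\[
X:=\log F',\qquad\lambda:=\log\frac1y,\qquad
\calR_j:=\{z\in\Hp:\,|z|<j\rho\},
\]
where $X(\infty)=0$. Each $X$ is bounded on $\bar\Hp$, but this is only used
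qualitatively.

\begin{lem}
Let $F\in\calU$.

\noindent{\rm(a)} For $|z|\ge2\rho$, we have $|F(z)-z|\le\rho$ and
$|X(z)|\le\log\frac43$.

\noindent{\rm(b)} On $\Hp$, we have $y|X'|\le3$ and $y^n|X^{(n)}|\le C_n$ for
$n\ge1$.

\noindent{\rm(c)} On $\calR_{13}$, we have $|F|\le14\rho$, $y|F'|\le1$ and
$|X|\le3\lambda$. Moreover, $\int_{\calR_{13}}|F'|^2\diff A\le1$.
\label{lem-koebe}
\end{lem}

\begin{proof}
Part (a) comes from the area theorem and \eqref{eq-ptwise}, and (b) from the
Koebe--Bieberbach inequality and Cauchy's estimates. By (a) and injectivity,
$|F|\le3\rho$ on $\calR_2$. Now (c) follows from the one-quarter theorem and
from integrating (b) along vertical lines, since $\rho$ is small.
\end{proof}

\section{A mountain pass and its logarithm}
\label{sec-pass}

\subsection{The statement}
In this section, we fix $F\in\calU$ and $w\in\Hp$ such that $\xi:=F(w)$ has
$|\xi|\le10\rho$.

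\begin{prop}
There is a continuous real function $M$ on the half-plane $\re\sigma>0$ with
the following properties.

\noindent{\rm(a)} For each $\sigma$ there are $z\in\bar\Hp$ and $\eta\in\C$
with $\e^\eta=F(z)-\xi$, such that
\[
M(\sigma)=y-\re(\sigma\eta),\qquad
M(\sigma')\ge y-\re(\sigma'\eta)-\ordo(|\sigma'-\sigma|)\quad\text{as }
\sigma'\to\sigma.
\]

\noindent{\rm(b)} If $y>0$ in {\rm(a)}, then $\eta=X(z)+\Log(\imag\sigma)$.

\noindent{\rm(c)} For every $a>\im w$,
\[
\im w+\re\sigma\,\log\frac1{\re\sigma}-C'|\sigma|\le M(\sigma)\le a+C_a|\sigma|.
\]
Here $C'$ and $C_a$ may depend on $F$ and $w$, but $C_{1/2}$ is absolute.
\label{prop-pass}
\end{prop}

The essential point is that (b) holds exactly, and not merely modulo
$2\pi\imag$.

\subsection{The inverse branch at infinity}
On the closed set $S:=\{\eta:\,\xi+\e^\eta\in F(\bar\Hp)\}$, put
\[
z(\eta):=F^{-1}(\xi+\e^\eta),\qquad
\Phi(\eta)=\Phi_\sigma(\eta):=z(\eta)-\imag\sigma\eta.
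\]
These functions are holomorphic near $S$, the interior of $S$ is given by
$y(\eta):=\im z(\eta)>0$, and
\[
\im\Phi=y-\re(\sigma\eta),\qquad\Phi'=\e^\eta/F'(z)-\imag\sigma.
\]
Outside some vertical strip $|\Phi'|$ is bounded below, and inside the strip
$|\eta|\le\mathrm{const}\,(1+|\Phi|)$. So a lift under $\Phi$ of a segment
remains bounded, with a bound which depends only on the size of the segment and
of the initial point. As the fibers of $\Phi$ are discrete, the lift has a
limit at the end of the segment.

If $\im\omega$ is bounded below and $|\omega|$ is large, the contraction
principle supplies a solution $h(\omega)$ of $\Phi(h)=\omega$ with
\begin{equation}
h(\omega)=\log\omega+\ordo(1),\qquad
z(h(\omega))=\omega+\imag\sigma\log\omega+\ordo(1),
\label{eq-far}
\end{equation}
locally uniformly in $\sigma$, where $-\frac\pi2<\arg\omega<\frac{3\pi}2$.
Since $\re\sigma>0$, this solution lies in the interior of $S$. Let
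$M=M(\sigma)$ be the infimum of all $m$ such that $h$ continues holomorphically
to $\{\im\omega>m\}$ with values in the interior of $S$. By Liouville's theorem
applied to $z\circ h$, $M$ is finite. The set
$\mathcal A:=h(\{\im\omega>M\})$ is open and relatively closed in
$\{\eta\in S:\im\Phi>M\}$, so it is a component of that set.

By the remarks on lifts, $h$ is bounded on bounded sets. Its cluster sets are
connected and discrete, so $h$ extends continuously to $\im\omega=M$. There is
a point $\omega_0$ on this line such that $\eta_0:=h(\omega_0)$ has
$y(\eta_0)=0$ or $\Phi'(\eta_0)=0$. Otherwise \eqref{eq-far} and the inverse
function theorem would extend $h$ to a larger half-plane. The points in
Proposition \ref{prop-pass}(a) will be $\eta_0$ and $z_0:=z(\eta_0)$.

\begin{lem}
If $y(\eta_0)>0$, there are $a_0>0$ and a path $\alpha:[-a_0,\infty[\,\to S$
with $\Phi(\alpha(a))=\omega_0+\imag|a|$, such that
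$\alpha(a)=h(\omega_0+\imag a)$ for $a\ge0$, $\alpha(a)\notin\mathcal A$ for
$a<0$, and $y(\alpha(-a_0))<a_0$.
\label{lem-ridge}
\end{lem}

\begin{proof}
As $\eta_0$ is a critical point, the ray $\omega_0+\imag\R_+$ has a second lift
starting at $\eta_0$. We use it for $a<0$. It stays outside the component
$\mathcal A$, and it can be continued as long as $y\ge|a|$. Suppose that this
inequality never fails. Then both ends of the curve $z\circ\alpha$ go to
$\imag\infty$, and they are nearly vertical because
$\diff\Phi/\diff z\to1$.

The curve is simple. Indeed, if $z(\alpha(a))=z(\alpha(a'))$, then
$\alpha(a)-\alpha(a')=2\pi\imag j$ for an integer $j$, and the values of
$\re\Phi$ differ by $2\pi j\re\sigma$. So $j=0$, whence $|a|=|a'|$ and $a=a'$.

Close the curve by a high horizontal segment, and orient the resulting Jordan
curve positively. The segment is then traversed from right to left, so
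$\re\Phi$ decreases along it, while it is constant on the rest. But the total
increment of $\re\Phi$ is $2\pi j\re\sigma\ge0$, where $j\in\{0,1\}$ is the
winding number about $w$. This is a contradiction.
\end{proof}

\subsection{Identification of the branch}

\begin{proof}[Proof of Proposition \ref{prop-pass}(b)]
Since $\Phi'(\eta_0)=0$, we know that
$X(z_0)+\Log(\imag\sigma)-\eta_0=2\pi\imag n_0$ for an integer $n_0$. Put
$\gamma(a):=h(\omega_0+a)$ for $a\in\R$, and consider
\[
\Theta(a_1,a_2):=\sigma\big(\alpha(a_1)-\gamma(a_2)\big)\quad\text{on}\quad
K:=[-a_0,a_*]\times[-a_*,a_*],
\]
where $a_*$ is large. With $z_1:=z(\alpha(a_1))$ and $z_2:=z(\gamma(a_2))$, we
have
\begin{equation}
z_1-z_2=-a_2+\imag|a_1|+\imag\Theta.
\label{eq-secant}
\end{equation}
So $\Theta$ vanishes only at the origin. In a local coordinate in which
$\Phi-\omega_0$ is a power, $\mathcal A$ is a sector bounded by $\gamma$, and
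$\alpha$ passes into it through the vertex. Hence the zero of $\Theta$ has
index $\pm1$.

Let $Z\subset K$ be the compact set where $\Theta\in[0,\infty[$. Let
$\Gamma(z_1,z_2)$ be the continuous logarithm of
$(F(z_1)-F(z_2))/(z_1-z_2)$ on $\bar\Hp\times\bar\Hp$ with $\Gamma(z,z)=X(z)$.
It tends to $0$ as $z_1\to\infty$, uniformly in $z_2$. On $Z\setminus\{0\}$, we
have $z_1-z_2\in\Hp$ by \eqref{eq-secant}, and
\[
F(z_1)-F(z_2)=\e^{\alpha(a_1)}\big(1-\e^{-\Theta/\sigma}\big),\qquad
\re\big(1-\e^{-\Theta/\sigma}\big)>0.
\]
Therefore
\[
2\pi\imag\,n:=\Gamma(z_1,z_2)+\Log(z_1-z_2)-\alpha(a_1)
-\Log\big(1-\e^{-\Theta/\sigma}\big)
\]
defines a continuous integer-valued function $n$ on $Z\setminus\{0\}$. Since
$z'(\eta_0)=\imag\sigma$, we have $z_1-z_2=\imag\Theta(1+\ordo(1))$ near the
origin. So $n$ becomes continuous on $Z$ if we put $n(0):=n_0$.

We claim that $n=0$ on $Z\cap\partial K$. The side $a_1=-a_0$ does not meet
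$Z$, since there $\im(z_1-z_2)<a_0$ by Lemma \ref{lem-ridge}. On $Z$ we have
$\re\alpha(a_1)\ge\re\gamma(a_2)$, so by \eqref{eq-far}, $a_1$ is large at all
the other points of $Z\cap\partial K$. At such points $\Gamma$ is small and
$\im\alpha(a_1)$ is close to $\frac\pi2$. The two principal logarithms have
imaginary parts in $]0,\pi[$ and $]-\frac\pi2,\frac\pi2[$, respectively. So
$2\pi|n|\le\pi+\ordo(1)$, which proves the claim.

If $n_0\ne0$, the compact set $\{n=n_0\}$ thus has a neighborhood
$O\subset K$ whose boundary is disjoint from $Z$. As $\Theta$ omits
$[0,\infty[$ on $\partial O$, its degree over $O$ at $0$ vanishes. This
contradicts the fact that its only zero has index $\pm1$.
\end{proof}

\subsection{Dependence on the parameter}

\begin{proof}[Proof of the rest of Proposition \ref{prop-pass}]
Let $m>M(\sigma)$. By the implicit function theorem and \eqref{eq-far}, the
branch $h_{\sigma'}$ exists on $\{\im\omega\ge m\}$ for $\sigma'$ near
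$\sigma$, and it converges to $h_\sigma$. So $M$ is upper semicontinuous.

Let $d$ be the order of the zero of $\Phi_\sigma-\omega_0$ at $\eta_0$, and let
$B$ be a small disk about $\omega_0$. For $\sigma'$ near $\sigma$,
$\Phi_{\sigma'}$ maps a connected neighborhood $O$ of $\eta_0$ properly onto
$B$, with degree $d$. On the convex set
$B':=B\cap\{\im\omega>M(\sigma')\}$, the branch $h_{\sigma'}$ is a section of
this map. If $d=1$, then $\eta_0\in\partial S$, so that
$\Phi_{\sigma'}(\eta_0)\notin B'$. If $d\ge2$, then $B'$ cannot contain all the
critical values, for the section would then extend to $B$, although $O$ is
connected. The critical points lie within $\Ordo(|\sigma'-\sigma|^{1/(d-1)})$
of $\eta_0$, so the critical values equal
$\Phi_{\sigma'}(\eta_0)+\ordo(|\sigma'-\sigma|)$. In both cases,
$M(\sigma')\ge\im\Phi_{\sigma'}(\eta_0)-\ordo(|\sigma'-\sigma|)$. This gives
(a) and the continuity of $M$.

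On $\{y\ge a\}$, the branch $\eta=\log(F(z)-\xi)$ which agrees with
\eqref{eq-far} is single-valued. Its imaginary part is bounded and its real
part is bounded below, so $-\re(\sigma\eta)\le C_a|\sigma|$. By Lemma
\ref{lem-koebe}(a), $C_{1/2}$ is absolute. Suppose $M>a+C_a|\sigma|$. Then the
connected set formed by $h(\{\im\omega\ge M\})$ and, if $y(\eta_0)>0$, the path
$\alpha$, remains in $\{y>a\}$ and on this branch. But it contains a point with
$-\re(\sigma\eta)\ge M$, namely $\eta_0$ or $\alpha(-a_0)$. This contradiction
proves the upper bound in (c).

Finally, lift the ray $\{w+\imag r:r>0\}$ so that its upper end lies in
$\mathcal A$. As $r\to0^+$, $\Phi\to\infty$ while $z$ stays bounded, so by
\eqref{eq-far} the lift leaves $\mathcal A$. Hence $\im\Phi\le M$ somewhere on
it. Along the lift, $\im\Phi\ge\im w+r-\re\sigma\log r-C'|\sigma|$. Minimizing
over $r$ gives the lower bound.
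\end{proof}

\section{The signed count of critical points}
\label{sec-count}

\subsection{Two families of weights}
Let $Y$ be smooth on $[0,1]$, with $Y(0)=0$ and $0.99\le b:=Y'\le1$. For
$0<s\le\min\{y,1\}$, put
\[
\ell(s):=\int_s^1\frac{\diff r}{Y(r)},\qquad
\Lambda:=\ell(s)-\frac{y-s}{Y(s)},\qquad\text{so that}\quad
\partial_s\Lambda=\ell''(s)(y-s)\ge0.
\]
For $p\in\C$ and $q>0$, we write
\begin{equation}
\sigma:=\frac{pY(s)}{q},\quad\zeta:=-X(z)-\log(\imag\sigma),\quad
\Xi:=F(z)-\e^{-\zeta},\quad T:=\re(p\zeta)-q\Lambda.
\label{eq-defs}
\end{equation}
The logarithm is the principal one when $\re\sigma>0$. We choose $p$ and $q$ in
two ways.

\smallskip
\noindent\emph{Case} (L). Let $0<|t|<2$, $\delta:=2-|t|$ and
$0\le\vartheta\le\delta^2/8$. We take $Y(s)=s$ and the constants
\[
p:=2-t,\qquad q:=\tfrac14\big(|p|^2-\vartheta|t|^2\big).
\]
Then $\re p\ge\delta$ and $|p|^2/8\le q\le|p|^2/4$.

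\smallskip
\noindent\emph{Case} (Q). Fix a smooth $\phi_0:\C\to[0,1]$ which is supported
in $|u-1|<\frac14$ and equals $1$ on $|u-1|\le\frac18$. For a small
$\epsilon_0>0$, put
\[
f(u):=|u|^2-\epsilon_0\phi_0(u),\qquad p:=2\partial f(u),\qquad
q:=\re(pu)-f(u).
\]
Then $u\mapsto p$ is a diffeomorphism, $\diff q=\re(u\,\diff p)$, and
$f\asymp q\asymp|p|^2\asymp|u|^2$. Off the support of $\phi_0$, we have
$p=2\bar u$ and $q=|u|^2$. We require that $\Lambda>0$ and $u=\zeta/\Lambda$,
so that $T=\Lambda f(u)$. Thus $T$ is the Gaussian exponent
$|\zeta|^2/\Lambda$, lowered near $u=1$. This dent suppresses the bulk of the
points, where $X$ is small. With $\varrho(u):=\Log(2q/(pu))$, which is smooth
and supported in $|u-1|<\frac14$, the relation for $\zeta$ in \eqref{eq-defs}
reads
\begin{equation}
\zeta-\Log\zeta-\varrho(\zeta/\Lambda)=-X(z)-\Log\big(2\imag Y(s)\Lambda\big).
\label{eq-implicit}
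\end{equation}
We seek $\zeta$ in $\mathcal O:=\{|\zeta|>C_0,\ |\arg\zeta|<\frac{3\pi}4\}$,
with $C_0$ large. The differential in $\zeta$ of the left-hand side is the
identity plus $\Ordo(1/|\zeta|)$. So there is at most one solution, and it is
smooth in $(z,s)$ on the open set where it exists. Any condition on $T$ will
include the existence of $\zeta$.

\smallskip
The absolute constants are chosen in the order $\epsilon_0$, $C_0$, $\rho$, and
finally a large level $\tau_0$. In case (Q), Lemma \ref{lem-koebe}(c) gives
$|\zeta\e^\zeta|\asymp|\zeta u|/(Y|F'|)\ge cT$ for $z\in\calR_{13}$. As
$\zeta\e^\zeta$ is bounded on $\partial\mathcal O$, the set $\{T\ge\tau_0\}$
stays away from the boundary of the set where $\zeta$ exists.

In both cases, $\diff T=\re(p\,\diff\zeta)-q\,\diff\Lambda$ and
$p\e^\zeta\diff\Xi=p\,\diff\zeta-\imag q\,\diff z/Y(s)$. Hence
\begin{equation}
\diff T=\re\big(p\e^{\zeta}\diff\Xi\big)-q\,\ell''(s)(y-s)\,\diff s.
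\label{eq-contact}
\end{equation}
Let $J$ be the Jacobian of $z\mapsto\Xi(z,s)$, and let $G$ and $v$ be the
restrictions of $\Xi$ and $T$ to $s=y$. The map $G$ is the analogue of the
critical point map of \cite{OA1}, \cite{BIPS}.

\begin{lem}
Suppose that $T\ge\tau_0$ and $|z|\ge2\rho$, and that either $|z|\le13\rho$ or
$|\Xi|\le10\rho$. Then $|\Xi-z|\le2\rho$.
\label{lem-confine}
\end{lem}

\begin{proof}
As $\Xi=F-\imag\sigma F'$, it suffices to show that $|\sigma|\le\rho/2$. In
case (Q),
\begin{equation}
|\sigma|\le CY(s)\sqrt{\ell(s)/T}\le C/\sqrt{\tau_0}.
\label{eq-sigma}
\end{equation}
In case (L), if $|\sigma|>\rho/2$, then $y\le C|\sigma|$ under either
hypothesis. This gives $T\le|p|y/|\sigma|+C\le C<\tau_0$.
\end{proof}

\subsection{A covering property}

\begin{lem}
In either case, if $\xi\in F(\Hp)$, $|\xi|\le10\rho$ and $\tau\ge\tau_0$, there
is a point $(z,s)$ with $z\in\calR_{13}$, $0<s\le y$, $\Xi=\xi$ and $T=\tau$.
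\label{lem-cover}
\end{lem}

\begin{proof}
With $M$ as in Proposition \ref{prop-pass} and $\sigma=pY(s)/q$, put
\[
\Omega:=\frac{q}{Y(s)}\big(M(\sigma)-s-Y(s)\ell(s)\big),\qquad0<s\le1.
\]
At $s=1$, part (c) gives $\Omega\le-q/2+C|p|<\tau_0$. Let $(z,\eta)$ be as in
part (a), and put $\zeta:=-\eta$. Then $\Omega=\re(p\zeta)-q\Lambda$. If we
freeze $z$ and $\zeta$ and vary $s,p,q$, this expression remains a lower bound
for $\Omega$, to first order.

In case (L), $\Omega\to+\infty$ as $s\to0^+$, by part (c). Take the largest $s$
with $\Omega\ge\tau$. Then $\Omega=\tau$, and the lower bound shows that
$\partial_s\Lambda\ge0$, that is, $y\ge s$. In particular $y>0$, so
\eqref{eq-defs} holds by part (b), with $\Xi=\xi$. Lemma \ref{lem-confine}
shows that $z\in\calR_{13}$.

In case (Q), we let $u\ne0$ be a free parameter in the sector
$|\arg u|\le\frac\pi2-\epsilon$, where $\epsilon>0$ is small depending on $F$.
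The function $s+Y\ell$ has derivative $b\ell>0$, and it equals $\im w$ at some
$s_1\in\,]0,1[$. By the lower bound in (c), $\Omega(s_1,u)\to+\infty$ as
$u\to+\infty$ along the real axis. So $\Omega(s_2,u)>\tau$ for some $s_2>s_1$
and some $u$. For $s\ge s_2$, the upper bound in (c) gives
$\Omega\le-c'q+C_a|p|$ with $c'>0$. Hence the set
$\{s\ge s_2,\ \Omega\ge\tau\}$ is compact. Take a point $(s,u)$ in it with $s$
maximal. Then $\tau=\Omega(s,u)=\max\Omega(s,\cdot)$. As before, $y\ge s$ and
\eqref{eq-defs} holds with $\Xi=\xi$.

The differential in $u$ of the lower bound is
$\re((\zeta-\Lambda u)\diff p)$. If $u$ is an interior point, we get
$\zeta=\Lambda u$ and $\tau=\Lambda f(u)$. If $u$ is on a boundary ray,
variation along the ray gives $\re(\bar u\zeta)=\Lambda|u|^2$, and again
$\tau=\Lambda f(u)$. So $\Lambda>0$ and \eqref{eq-sigma} holds, which puts $z$
in $\calR_{13}$. Then $|\e^{-\zeta}|\le24\rho$, so that $\re\zeta>C_0$ and
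$\zeta\in\mathcal O$. Since $|\im\zeta|\le\sup|X|+\pi$, we have
$|\arg\zeta|<\frac\pi2-\epsilon$ for small $\epsilon$. Turning $u$ inwards from
a boundary ray would therefore increase $\Omega$. So $u$ is an interior point,
and we are done.
\end{proof}

\subsection{The counting inequality}
Put $\calR^*:=\calR_7\cup\{z\in\calR_{13}:|G(z)|\le10\rho\}$, and for
$\tau\ge\tau_0$,
\[
\calN(\xi,\tau):=-\sum_{z\in\calR^*:\ G(z)=\xi,\ v(z)>\tau}\sgn J_G(z).
\]

\begin{prop}
For almost every $(\xi,\tau)$ with $\tau\ge\tau_0$,
\[
\calN(\xi,\tau)\ge-2\,\#\{(z,s):\,z\in\calR_{13},\ \Xi=\xi,\ T=\tau,\ J<0\}.
\]
In case {\rm(L)}, we have $\calN\ge0$ almost everywhere.
\label{prop-count}
\end{prop}

\begin{proof}
By Sard's theorem, we may assume that all the values which occur are regular,
and that $\xi\notin F(\R)$. Let $\calR:=\calR_{13}$ if $|\xi|\le10\rho$, and
$\calR:=\calR_7$ otherwise. Consider the curve
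$\{(z,s):z\in\calR,\ \Xi=\xi,\ T\ge\tau\}$. By Lemma \ref{lem-confine}, it
stays away from the circular boundary of $\calR$. It also stays in some region
$y\ge y_1>0$, because $\sigma\to0$ as $y\to0$.

Cut the curve off along the surface $s=\epsilon$ in case (L), and
$\Lambda=\epsilon$ in case (Q). These surfaces are graphs over
$\calR\cap\{y\ge y_1/2\}$. On them, $\Xi\to F$ and $T\to+\infty$ uniformly as
$\epsilon\to0^+$. So for small $\epsilon$, the degree of $\Xi$ on the surface
is $1_{F(\calR)}(\xi)$.

What remains of the curve is compact. Orient it so that $s$ decreases where
$J>0$; by \eqref{eq-contact}, $T$ increases there. An endpoint on $s=y$ is an
initial point precisely when $J_G>0$, and one on $T=\tau$ precisely when $J>0$.
Since initial and terminal points are equal in number,
\[
\calN(\xi,\tau)=\sum_{z\in\calR,\ \Xi=\xi,\ T=\tau}\sgn J-1_{F(\calR)}(\xi).
\]
If $\xi\in F(\calR)$, then $|\xi|\le10\rho$, and the sum has at least one term
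by Lemma \ref{lem-cover}. This gives the inequality. In case (L), $\Xi$ is
holomorphic in $z$, so $J\ge0$.
\end{proof}

We shall use this together with the area formula
\begin{equation}
\iint\calN(\xi,\tau)\,\Psi'(\tau)\,\diff\tau\,\diff A(\xi)
=-\int_{\calR^*}\Psi(v)J_G\,\diff A,
\label{eq-area}
\end{equation}
for increasing $\Psi$ which vanish on $]-\infty,\tau_0]$. In both applications
the integrals converge absolutely.

\section{Integral means with complex exponent}
\label{sec-gap}

\subsection{The Jacobian in case (L)}
In this section we are in case (L). Put
$\beta:=(1-\vartheta)|t|^2/4$, $W:=|\e^{tX}|$, and
\[
Z:=2\imag yX'+\gamma,\qquad
\gamma:=1-\frac{2q}p=\frac{\bar t}2+\frac{\vartheta|t|^2}{2p}.
\]
Then $|\gamma|\le1-\delta/4$ and $1\le|p|/q\le8/\delta$. Direct calculation
gives
\begin{equation}
G=F-\frac{\imag p}{q}yF',\qquad
J_G=\frac{|p|^2}{4q^2}|F'|^2\big(|Z|^2-1\big),\qquad
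\e^v|F'|^2=C_p\,y^{\beta-1}W,
\label{eq-lin}
\end{equation}
where $C_p=|(\imag p/q)^{-p}|\asymp1$. By \eqref{eq-contact},
$\diff v=\re(P\,\diff G)$ with $P:=p/(F-G)$.

\begin{lem}
We have
\[
-\int_{\calR^*}(\e^v-\e^{\tau_0})_+J_G\,\diff A\le
\frac\vartheta q\int_{\calR_2}\e^v|F'|^2\diff A+\frac{C}{\delta^2\beta}.
\]
\label{lem-parts}
\end{lem}

\begin{proof}
Since $|J_G|\le C\delta^{-2}|F'|^2$, and $W\asymp1$ off $\calR_2$, we may
replace the left-hand side by $-\int_\Hp\phi\,\e^vJ_G\diff A$. Here $\phi$ is a
fixed cutoff which equals $1$ on $\calR_2$ and vanishes for $|z|\ge7\rho$. Now
\[
W|Z|^2=\frac{16y^2}{|t|^2}\partial\bar\partial W
+4y\re\Big(\frac{\bar\gamma}t\,2\imag\partial W\Big)+|\gamma|^2W.
\]
Multiply by $\phi y^{\beta-1}$ and integrate by parts. There is no contribution
from $y=0$, and the derivatives of $\phi$ contribute $\Ordo(|t|^{-2})$. Up to
this error, $\int\phi y^{\beta-1}W(|Z|^2-1)\diff A$ is
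$\int\phi y^{\beta-1}W\diff A$ times
\[
\frac{4\beta(\beta+1)}{|t|^2}-4\beta\re\frac{\bar\gamma}t+|\gamma|^2-1
=\Big|\frac{2\beta}t-\gamma\Big|^2-\vartheta
=\frac{\vartheta^2|t|^2}{|p|^2}-\vartheta=-\frac{4q\vartheta}{|p|^2}.
\]
The assertion follows from \eqref{eq-lin}.
\end{proof}

\subsection{Two auxiliary lemmas}
A Whitney square is a set $Q=I\times[|I|,2|I|]$ with $I$ a dyadic interval. We
write $z_Q$ for its center, and $r_Q:=|I||F'(z_Q)|$.

\begin{lem}
Every Whitney square has a point in its middle half where
$\big||Z|^2-1\big|\ge c\delta^3$.
\label{lem-nondeg}
\end{lem}

\begin{proof}
Put $j:=|Z|^2-1$, $\Dop:=2\imag y\partial$ and
$\bar\Dop:=-2\imag y\bar\partial$. Then $\bar\Dop Z=Z-\gamma$ and
$[\Dop,\bar\Dop]=\bar\Dop-\Dop$, so that
$\bar\Dop\Dop Z=2\Dop Z-Z+\gamma$. Differentiation of $j$ gives
\[
\Dop Z=\bar\gamma Z^2-Z+\mathcal E,\qquad\mathcal E:=Z(\Dop j-j)-j\,\Dop Z.
\]
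We apply $\bar\Dop$ and compare the two expressions for $\bar\Dop\Dop Z$. The
result is
\[
2(1-|\gamma|^2)Z=2\mathcal E-\bar\Dop\mathcal E.
\]
By Lemma \ref{lem-koebe}(b), it follows that
$|j|+y|\nabla j|+y^2|\nabla^2j|\ge c\delta$ everywhere. As
$y^3|\nabla^3j|\le C$, Taylor's formula on a disk of radius $c\delta|I|$ about
$z_Q$ finishes the proof.
\end{proof}

\begin{lem}
Let $g:[0,1]^2\to\R^2$ have derivatives of orders $1,\ldots,9$ bounded by $C$.
Let $\Pi$ be a rectangle whose sides are at least $h$, where $0<h\le1$. Then
$\int_{g^{-1}(\Pi)}|J_g|\diff A\le Ch^{-1/2}|\Pi|$.
\label{lem-valence}
\end{lem}

\begin{proof}
Use $\Ordo(h^{-1/2})$ subsquares of side at most $h^{1/4}$. On each of them,
the Taylor polynomial of degree $8$ approximates $g$ within $Ch^2$ in $C^1$. By
B\'ezout's theorem, a point has at most $64$ nondegenerate preimages under this
polynomial map. So each subsquare contributes at most $C|\Pi|+Ch^{5/2}$.
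\end{proof}

\subsection{A lower bound for the counting function}
In this subsection, $A\lesssim A'$ means that $A\le C\delta^{-C}A'$. The
constants do not depend on $\vartheta$.

\begin{lem}
Let $Q$ be a Whitney square which meets $\calR_2$, with $v(z_Q)\ge\tau_0+C$.
Let $B_Q$ be the disk with center $F(z_Q)$ and radius $Cr_Q/\delta$. Then
\[
\int_{B_Q}\int_{|\tau-v(z_Q)|\le C}\calN\,\diff\tau\,\diff A\gtrsim r_Q^2.
\]
\label{lem-local}
\end{lem}

\begin{proof}
Rescale the source and the target so that $|I|=r_Q=1$. By Lemma
\ref{lem-nondeg}, there is a disk $B\subset Q$ of radius $\gtrsim1$ such that
$G$ is injective on $\bar B$ and $|J_G|\gtrsim1$ there. We may take $B$ so
small that $\arg F'$ varies by less than $1$ on it. The image of the concentric
disk of half the radius contains a disk $B'\subset B_Q$ of radius
$\gtrsim1$ and at most $\frac12$. We can arrange that $B'$ avoids the circle
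which was $|\xi|=10\rho$ before rescaling.

Let $F_1,v_1,P_1$ be the compositions of $F,v,P$ with $(G|_B)^{-1}$, as
functions on $B'$. Their derivatives are $\lesssim1$, and $|P_1|\gtrsim1$. If
$z\notin B$ and $G(z)\in B'$, the one-quarter theorem and injectivity give
\begin{equation}
|F(z)-F_1(G(z))|\gtrsim1.
\label{eq-apart}
\end{equation}

Let $\chi\ge0$ be a bump function supported in $B'$, with $\int\chi\gtrsim1$
and $\chi+|\nabla\chi|\lesssim1$. Fix $K\in C_c^\infty(]-1,1[)$ with
$K'(0)=1$. For $0<\epsilon<1$, put
\[
a(\xi,\tau):=\chi(\xi)K'\big((\tau-v_1(\xi))/\epsilon\big),\qquad
g:=v-v_1\circ G.
\]
The forms below are compactly supported in $\calR^*$, by Lemma
\ref{lem-confine} and because $v\to+\infty$ as $y\to0^+$. We have
$\diff v\wedge\diff\bar G=\frac12P\,\diff G\wedge\diff\bar G$. So Stokes'
theorem for the form $\epsilon\chi(G)K(g/\epsilon)\,\diff\bar G$, together with
the area formula, gives
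\begin{equation}
\iint\calN\,\partial_\xi a\,\diff\tau\,\diff A
=\frac12\int_{\calR^*}P\,a(G,v)J_G\,\diff A.
\label{eq-test}
\end{equation}
The disk $B$ contributes $\pm\frac12\int\chi P_1\diff A$ to the right-hand
side, which has modulus $\gtrsim1$. Off $B$, we write $F_1,P_1$ for
$F_1\circ G,P_1\circ G$. Since $\diff g=\re((P-P_1)\diff G)$ and
$P/(P-P_1)=(F_1-G)/(F_1-F)$, we have
\[
P\,a(G,v)\,\diff G\wedge\diff\bar G
=2\epsilon\,\chi(G)\frac{F_1-G}{F_1-F}\,\diff\big[K(g/\epsilon)\big]\wedge
\diff\bar G.
\]
After another application of Stokes' theorem and \eqref{eq-apart}, the
contribution from $\calR^*\setminus B$ is
\begin{equation}
\lesssim\epsilon\int_{G^{-1}(B')\setminus B}
\bigg(\frac{|\diff G\wedge\diff\bar G|}{|F-F_1|}
+\frac{|\diff F\wedge\diff\bar G|}{|F-F_1|^2}\bigg).
\label{eq-others}
\end{equation}

We claim that the last integral is $\lesssim1$. For the part where
$|F-F_1|\le C/\delta$, this follows from \eqref{eq-apart}, the bound
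$|\nabla G|\lesssim|F'|$, and injectivity of $F$. Next, consider the part where
$|F-F_1|\asymp R$, for a dyadic $R\ge C/\delta$. There
$R\asymp|F-G|=|p|y|F'|/q$. So this part is covered by Whitney squares $Q'$ with
$r_{Q'}\asymp qR/|p|$. Their number is $\lesssim1$, since their images under
$F$ do not overlap. On each of them, apply Lemma \ref{lem-valence} with
$h=1/R$, first to $G/R$, and then to each pair formed by a component of $F/R$
and a component of $G/R$. The integrals of the two numerators are seen to be at
most $CR^{1/2}$ and $CR^{3/2}$, respectively. Summation over $R$ proves the
claim.

We can now choose $\epsilon\gtrsim1$ so that \eqref{eq-test} has modulus
$\gtrsim1$. As $|\partial_\xi a|\lesssim1$ and $\calN\ge0$, the lemma follows.
\end{proof}

\begin{prop}
There are absolute $c,C,N$ such that, with $\beta(t)$ as in Theorem
\ref{thm-gap},
\[
\int_{-13\rho}^{13\rho}\big|\e^{tX(x+\imag y)}\big|\diff x\le
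C(2-|t|)^{-N}y^{-\beta(t)},\qquad F\in\calU,\quad|t|<2,\quad0<y\le13\rho.
\]
\label{prop-gap}
\end{prop}

\begin{proof}
We may assume $t\ne0$. For each integer $j$, consider the squares of Lemma
\ref{lem-local} with $j\le v(z_Q)<j+1$. By Vitali's lemma, there is a
subfamily with disjoint disks $B_Q$ whose triples cover all the sets $F(Q)$.
These sets do not overlap and have area $\asymp r_Q^2$. So $\sum r_Q^2$ over
the whole family is $\lesssim$ the sum over the subfamily. Apply Lemma
\ref{lem-local}, multiply by $\e^j$, and sum over $j$. The squares with
$v(z_Q)<\tau_0+C$ carry a bounded amount of $\e^v|F'|^2\diff A$, so we obtain
\[
\int_\C\int_{\tau_0}^\infty\calN\e^\tau\diff\tau\,\diff A\ge
c_1\delta^{N_1}\int_{\calR_2}\e^v|F'|^2\diff A-C,
\]
with absolute $c_1,N_1$. We combine this with \eqref{eq-area} and Lemma
\ref{lem-parts}. If $\vartheta=c\delta^{N_1+2}$ with $c$ small, then
$\vartheta/q\le\frac12c_1\delta^{N_1}$. The integral is finite, so it follows
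that
\[
\int_{\calR_2}y^{\beta-1}W\,\diff A\le C\delta^{-N}/\beta,\qquad N:=N_1+2.
\]
The function $(W-2)_+$ is subharmonic on $\Hp$ and vanishes off $\calR_2$.
Hence $I(y):=\int(W-2)_+\diff x$ is convex and decreasing. Therefore
$y^\beta I(y)\le\beta\int_0^yr^{\beta-1}I(r)\diff r\le C\delta^{-N}$, as
required.
\end{proof}

\section{The critical exponent}
\label{sec-end}

\subsection{Preliminary estimates}
We now work in case (Q), with $z\in\calR_{13}$. Write $\ell=\ell(y)$, so that
$\lambda\le\ell\le\lambda/0.99$, and put
\[
V:=\frac{|\lambda-X|^2}\ell,\qquad V_0:=\frac{|\lambda-X|^2}\lambda,\qquad
\calG:=\{z\in\calR_{13}:|X|\ge0.9\lambda\}.
\]
Then $V\le V_0\le16\lambda$, and
\begin{equation}
\e^{V_0}|F'|^2=y^{-1}\e^{|X|^2/\lambda}.
\label{eq-V0}
\end{equation}
On the surface $s=y$ we have $\Lambda=\ell$, and we put $m:=u-1$. By
\eqref{eq-implicit}, $\zeta=\lambda-X+\Log u+\Ordo(1)$ and
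$1/\ell\le|u|\le C$ there. Since $\rho$ is small, it follows that
\begin{equation}
\ell|u|^2=V+\Ordo(1),\qquad|m+X/\lambda|\le0.05.
\label{eq-compare}
\end{equation}
Moreover, $\zeta$ exists whenever $V\ge2\tau_0$. Indeed,
$\re(\lambda-X)\ge0$, and the contraction principle applies in the disk of
radius $\frac12|\lambda-X|$ about $\lambda-X$. With $N$ as in Proposition
\ref{prop-gap}, let $\epsilon_1:=1/(2N)$ and
\[
\mathcal B:=\big\{z\in\calR_{13}:\ v\ge\tau_0,\ \
|m|\le\max\{0.96,1-\lambda^{-\epsilon_1}\}\big\}.
\]

\begin{lem}
{\rm(a)} For $0<y<13\rho$, the integral of $\e^{|X|^2/\lambda}\diff x$ over
$\{x:z\in\calR_{13}\setminus\calG\}$ is at most $C$.

\noindent{\rm(b)} We have $\int_{\mathcal B}\e^v|F'|^2\diff A\le C$.
\label{lem-bulk}
\end{lem}

\begin{proof}
(a) If $|X|\le0.9\lambda$, completion of the square gives
\[
\e^{|X|^2/\lambda}\le C\lambda\int_{|t|\le1.9}|\e^{tX}|\,y^{|t|^2/4}\diff A(t).
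\]
By Proposition \ref{prop-gap}, the integral in $x$ is at most
$C\lambda\int_\C\e^{-c\lambda|t|^2}\diff A(t)\le C$.

(b) We have
\[
\ell|u|^2=2\re(\bar u\zeta)-\ell|u|^2\le2\re\big(\bar u(\lambda-X)\big)
-\lambda|u|^2+C.
\]
With $t:=-2\bar m$, this says that
$\e^v|F'|^2\le C|\e^{tX}|\,y^{|t|^2/4-1}$. If $|t|\le\frac14$, the dent
supplies an additional factor $y^{\epsilon_0}$. A change of $t$ by $1/\lambda$
alters the bound by a bounded factor. So we may restrict $t$ to a net of
$\Ordo(\lambda^2)$ points, and apply Proposition \ref{prop-gap} to each of
them. The integral over a horizontal section of $\mathcal B$ is then at most
$Cy^{-1}\lambda^C\e^{-c\sqrt\lambda}$, which is integrable in $y$.
\end{proof}

Fix a smooth increasing function $\chi$ with $\chi=0$ on $]-\infty,\tau_0]$ and
$\chi=1$ on $[\tau_0+1,\infty[$, and let
$\Psi(\tau):=\int_{-\infty}^\tau\chi(r)\e^r\diff r$.

\subsection{The estimate from above}

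\begin{lem}
We have
\[
\int_{\calR^*}\Psi(v)J_G\,\diff A\le
C+C\int_\calG\frac{\e^V|F'|^2}{(1+V)^2}\,\diff A.
\]
\label{lem-upper}
\end{lem}

\begin{proof}
By \eqref{eq-contact}, the Jacobian of $(\Xi,T)$ has modulus
$q|J|\,\partial_s\Lambda$. So by Proposition \ref{prop-count} and
\eqref{eq-area}, the left-hand side is at most
\begin{equation}
2\int_{\calR_{13}}\int_{\{s:\,T\ge\tau_0,\ J<0\}}
\e^Tq\,|J|\,\partial_s\Lambda\,\diff s\,\diff A.
\label{eq-negative}
\end{equation}
Differentiate \eqref{eq-implicit} in $z$ with $s$ fixed, and write $Y=Y(s)$. We
find that $|\partial\zeta|\le C/y+C/(Y\Lambda)$ and
$|\bar\partial\zeta|\le C/(Y\Lambda)$. Here we use that
$\Lambda\asymp|\zeta|$ on the support of $\varrho$. Since
$|\e^{-\zeta}|\asymp Y|F'|/|u|$, this gives
\[
|\partial\Xi-F'|\le C|F'|\Big(\frac{Y}{|u|y}+\frac1{|\zeta|}\Big),\qquad
|\bar\partial\Xi|\le\frac{C|F'|}{|\zeta|}.
\]
As $C_0$ is large, $J<0$ is possible only if $1\le y/Y\le C/|u|$, and then
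$|J|\le C|F'|^2/|\zeta|^2$. At such a point, $|u|\le C$ and
\[
0\le\ell-\Lambda\le C/|u|\le\Lambda,\qquad
\zeta=\lambda-X+\Ordo(1+|\Log u|).
\]
Consequently, $\Lambda|u|^2=V+\Ordo(1)$. If also $T\ge\tau_0$, then
$T\le V+C$, $V\ge1$, $q\asymp|u|^2\asymp V/\ell$ and $|\zeta|^2\asymp V\ell$.
For fixed $z$, $\Lambda$ is confined to an interval of length
$C\sqrt{\ell/V}$. So the inner integral in \eqref{eq-negative} is at most
$C\e^V|F'|^2/((1+V)\ell)$.

On $\calG$, it remains to note that $1+V\le C\ell$. Off $\calG$, we have
$V\ge c\lambda$. So by \eqref{eq-V0} and Lemma \ref{lem-bulk}(a), the
contribution from there is at most
$C\int_0^{13\rho}\diff y/(y\lambda^2)\le C$.
\end{proof}

\subsection{An identity for the Gaussian weight}
In this subsection, $s=y$, $Y=Y(y)$, $b=b(y)$, and $|m|\ge\frac12$, so that
$v=|\zeta|^2/\ell$. Put
\[
\Dop:=2\imag Y\partial,\qquad\bar\Dop:=-2\imag Y\bar\partial,\qquad
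\Lop\Pi:=\frac{\re(\Dop-b)\Pi}{4Y^2}=\frac14\re\big(2\imag\partial(\Pi/Y)\big).
\]
Then $\Dop\ell=\bar\Dop\ell=-1$, $\Dop Y=\bar\Dop Y=bY$ and
$[\Dop,\bar\Dop]=b(\bar\Dop-\Dop)$. By \eqref{eq-implicit},
$2\imag YF'=u\e^{-\zeta}$, and
\[
n:=\Dop\zeta=\Ordo(1),\qquad
\kappa:=-\bar\Dop\zeta=\frac{(b-1/\ell)u}{u-1/\ell}=\Ordo(1).
\]
With $E:=\exp(v-2\re\zeta)=\exp(\ell|m|^2-\ell)$, we obtain
\begin{equation}
4Y^2\e^vJ_G=E\big(|n+u|^2-|\kappa|^2\big),\qquad4Y^2\e^v|F'|^2=E|u|^2.
\label{eq-JE}
\end{equation}

\begin{lem}
There are functions $\Pi$ and $\Pi_0$ with $|\Pi|+\e^v|\Pi_0|\le CE$ and
$|\Pi-\e^v\Pi_0|\le C|u|E$, such that $\Lop\Pi_0=J_G-|F'|^2$ and
\[
\e^vJ_G-\Lop\Pi=\e^v|F'|^2\bigg\{\frac{1-b}{|m|^2}
-\frac{1-|m|^2}{v|m|^2}\Big(1-\frac{1-b}{|m|^2}\Big)
+\Ordo\Big(\frac1{v\ell}\Big)\bigg\}.
\]
\label{lem-identity}
\end{lem}

\begin{proof}
For functions $g,\varphi$ of $\zeta,\bar\zeta,\ell$, the chain rule and the
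commutator relation give
\begin{align}
4Y^2\Lop(g\bar n+\bar g\kappa)&=\re\big[g_\zeta(|n|^2-|\kappa|^2)
-\bar g_\ell(n+\kappa)\big],
\label{eq-null}\\
4Y^2\Lop\varphi&=\re\big[\varphi_\zeta n-(\bar\varphi)_\zeta\kappa
-\varphi_\ell-b\varphi\big].\notag
\end{align}
Here subscripts denote partial derivatives. Note that $E_\zeta=\bar mE$ and
$E_\ell=-|u|^2E$. Let $\Ei$ be the exponential integral, so that
$\Ei'(r)=\e^r/r$. We put $\Pi:=g\bar n+\bar g\kappa+\varphi$, where
\[
g:=\frac E{\bar m},\qquad
\varphi:=H+E\Big(\frac1{\bar m}-\frac1m\Big),\qquad
H:=E-(\ell-1)\e^{-\ell}\Ei(\ell|m|^2).
\]
Then $H=\re\varphi$ and $g_\zeta=E$, and differentiation gives
\begin{gather*}
\varphi_\zeta=E\Big(\bar u-\frac{\bar u}m+\frac1{\ell m}+\frac1{\ell m^2}\Big)
=2\bar uE+\bar g_\ell,\\
\big(\bar g_\ell+(\bar\varphi)_\zeta\big)\kappa=2(H_\zeta-\bar uE)\kappa
=-2E\Big(b-\frac1\ell\Big)\frac um,\\
H_\ell+H=(1-|u|^2)E-\e^{-\ell}\Ei(\ell|m|^2)
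-\Big(1-\frac1\ell\Big)E\Big(1-2\re\frac um\Big).
\end{gather*}
When we subtract the two relations \eqref{eq-null} from \eqref{eq-JE}, all the
terms with $n$ cancel, and we are left with
\[
4Y^2(\e^vJ_G-\Lop\Pi)=\frac E\ell-\e^{-\ell}\Ei(\ell|m|^2)
+(1-b)\Big(2E\re\frac um-H\Big).
\]
Now insert $\Ei(r)=\e^r(r^{-1}+r^{-2}+\Ordo(r^{-3}))$ and
$2\re(u/m)-1=(|u|^2-1)/|m|^2$. The right-hand side becomes
\[
E\bigg\{(1-b)\frac{|u|^2}{|m|^2}
-\frac{1-|m|^2}{\ell|m|^2}\Big(1-\frac{1-b}{|m|^2}\Big)+\Ordo(\ell^{-2})\bigg\}.
\]
As $v=\ell|u|^2$, this is the asserted formula.

Next, put $E_0:=\e^{-2\re\zeta}$ and $\Pi_0:=-E_0(\bar n+\kappa+2\bar u)$.
Since $E_0\bar u=\e^{-\zeta}\,\overline{2\imag YF'}$, we have
$(\Dop-b)(E_0\bar u)=-E_0\bar un$. Together with \eqref{eq-null} for $g=-E_0$,
this gives $\Lop\Pi_0=J_G-|F'|^2$. Finally,
\[
\Pi-\e^v\Pi_0=E\Big(\frac{\bar u}{\bar m}\bar n+\frac um\kappa+2\bar u\Big)
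+\varphi,\qquad\varphi=E\cdot\Ordo(|u|+1/\ell)=\Ordo(|u|E).\qedhere
\]
\end{proof}

\subsection{The basic inequality and its consequence}

\begin{prop}
For every $Y$ as in Section \ref{sec-count},
\[
\int_\calG(1-b)\,\e^V|F'|^2\diff A\le C(1+\mathcal I),\qquad
\mathcal I:=\int_\calG\frac{\e^{V_0}|F'|^2}{(1+V_0)^{1+\epsilon_1}}\,\diff A.
\]
\label{prop-basic}
\end{prop}

\begin{proof}
Put $\Pi_1:=\Psi(v)\Pi_0+\chi(v)(\Pi-\e^v\Pi_0)$. By Lemma \ref{lem-identity},
\[
\Lop\Pi_1=\Psi J_G-\chi\,(\e^vJ_G-\Lop\Pi)+(\chi\e^v-\Psi)|F'|^2
+\frac{\chi'}{4Y^2}\re\big[(\Pi-\e^v\Pi_0)\Dop v\big].
\]
The last two terms are $\Ordo(|F'|^2)$. Indeed, $\chi\e^v-\Psi$ is bounded,
$\Dop v=\bar un-u\bar\kappa+|u|^2=\Ordo(|u|)$, and $v\le\tau_0+1$ on the
support of $\chi'$.

Let $\phi=\phi(m)$ be a cutoff which vanishes for $|m|\le\frac12$ and equals
$1$ for $|m|\ge\frac34$. By \eqref{eq-compare} and the boundedness of $X$,
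$\phi\Pi_1$ is compactly supported in $\calR_7$. So
$\int\Lop(\phi\Pi_1)\diff A=0$. Where $|m|\le\frac34$ and $v\ge\tau_0$, both
$\Psi|J_G|$ and $|\Pi_1\Dop\phi|/Y^2$ are at most $C\e^v|F'|^2$. By Lemma
\ref{lem-bulk}(b), we conclude that
\[
\int_{\calR^*}\Psi(v)J_G\,\diff A
=\int\phi\,\chi(v)\,(\e^vJ_G-\Lop\Pi)\,\diff A+\Ordo(1).
\]

Now insert the formula of Lemma \ref{lem-identity}. The first term is
nonnegative. On $\calG\cap\{V\ge2\tau_0\}$ we have $\phi=\chi=1$, by
\eqref{eq-compare}. So this term contributes at least
$c\int_\calG(1-b)\e^V|F'|^2\diff A-C$. The other two terms contribute
$\Ordo(1)$ on $\mathcal B$. Off $\mathcal B$, we have $z\in\calG$ and
$1-|m|^2\le2\lambda^{-\epsilon_1}\le C(1+V)^{-\epsilon_1}$. There, the two
terms are bounded below by $-C\e^V|F'|^2(1+V)^{-1-\epsilon_1}$. Since
$0.99V_0\le V\le V_0$, Lemma \ref{lem-upper} completes the proof.
\end{proof}

\begin{prop}
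For $F\in\calU$ and $0<y_0\le\rho$,
\[
\int_{y_0}^{2y_0}\int_{-\rho}^{\rho}\e^{|X|^2/\lambda}\,\diff x\,\frac{\diff y}y
\le C.
\]
\label{prop-end}
\end{prop}

\begin{proof}
The integral $\mathcal I$ is finite, since $\lambda$ is bounded on $\calG$. For
$0<\delta\le0.01$, take $Y(y)=(1-\delta)y$, so that $V=(1-\delta)V_0$.
Proposition \ref{prop-basic} gives
\[
\int_\calG\e^{(1-\delta)V_0}|F'|^2\diff A\le C(1+\mathcal I)/\delta.
\]
Multiply by $\delta^{\epsilon_1}$ and integrate over $0<\delta<\delta_0$. If
$V_0\ge1/\delta_0$, then
$\int_0^{\delta_0}\delta^{\epsilon_1}\e^{-\delta V_0}\diff\delta\ge
cV_0^{-1-\epsilon_1}$. Hence
\[
\mathcal I\le\e^{1/\delta_0}+C\delta_0^{\epsilon_1}(1+\mathcal I).
\]
With $\delta_0$ a small absolute constant, this shows that $\mathcal I\le C$.

Next, choose $Y$ with $b=0.99$ on $[y_0,2y_0]$ and $b=1$ off
$[\frac12y_0,3y_0]$. Then $\ell\le\lambda+C$, so that $V\ge V_0-C$. By
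Proposition \ref{prop-basic} and \eqref{eq-V0}, the part of the integral which
comes from $\calG$ is at most $C$. The rest is covered by Lemma
\ref{lem-bulk}(a).
\end{proof}

\section{Return to the exterior disk}
\label{sec-return}

\subsection{The class $\Sigma$}

\begin{proof}[Proof of Theorem \ref{thm-gap}, and of Theorem \ref{thm-main} for
$k=1$]
By \eqref{eq-ptwise}, we may assume that $R$ is close to $1$. Let
$j(z):=z+\sqrt{z^2-1}$ be the conformal mapping of $\C\setminus[-1,1]$ onto
$\D_e$. For $\psi\in\Sigma$ and $0<\epsilon<\rho/2$, the function
\[
F(z):=\frac\rho4\,\psi\Big(j\Big(\frac{2(z+\imag\epsilon)}\rho\Big)\Big)
-\mathrm{const}
\]
belongs to $\calU$ for a suitable constant. By Fatou's lemma, Propositions
\ref{prop-gap} and \ref{prop-end} remain valid for $\epsilon=0$. Consider the
sector
\[
\big\{w:\ \tfrac12(1+R)\le|w|\le R,\ \ |\arg w-\tfrac\pi2|\le\tfrac\pi4\big\}.
\]
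It corresponds under $z=\frac\rho4(w+1/w)$ to a region with $|x|\le\rho$ and
$y\asymp R-1$. There, $|\diff z/\diff w|\asymp1$,
$X=\log\psi'(w)+\Ordo(1)$ and $\lambda=L(R)+\Ordo(1)$. In view of
\eqref{eq-ptwise}, $|X|^2/\lambda=|\log\psi'(w)|^2/L(R)+\Ordo(1)$ as well.

Thus the two propositions give the asserted bounds for the area means of
$|(\psi')^t|$ and $\exp(|\log\psi'|^2/L(R))$ over the sector. By rotation of
$\psi$, they hold for the whole annulus $\frac12(1+R)\le|w|\le R$. Both
functions are subharmonic on $\D_e$, including at infinity. So their means over
$|w|=R$ do not exceed their means over the annulus.
\end{proof}

\subsection{Holomorphic motion}
We pass to $k<1$ and to the Bergman projection by means of standard Beltrami
solution families, as in \cite{Hed1}. Let $|\mu|\le1_\D$ and $\nu\in\D$, and
let $\psi_\nu$ be the principal solution of
$\bar\partial\psi_\nu=\nu\mu\,\partial\psi_\nu$. It depends holomorphically on
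$\nu$, and its restriction to $\D_e$ is in $\Sigma$ (see \cite{AIM},
Chapter~5). The function $g_\nu:=\nu^{-1}\log\psi_\nu'$ is holomorphic in
$\nu\in\D$, and $g_0$ is the Beurling transform of $\mu$. That is,
$g_0(1/z)=-z^2\Pop\mu^*(z)$ for $z\in\D$, where $\mu^*(z):=\mu(\bar z)$. Up to
an additive constant, every $\psi\in\Sigma^{\langle k\rangle}$ with $k<1$ is of
the form $\psi_k$.

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{cor-bergman}]
For fixed $R$, the function
\[
\nu\mapsto\int_0^{2\pi}\exp\big\{|g_\nu(R\e^{\imag\theta})|^2/L(R)\big\}
\frac{\diff\theta}{2\pi}
\]
is subharmonic on $\D$. By the case $k=1$ and \eqref{eq-ptwise}, it is at most
$C\exp((|\nu|^{-2}-1)L(R))$. By the maximum principle, it is at most $C$
throughout $\D$. The choice $\nu=k$ gives the theorem. The choice $\nu=0$ and
$R=1/r$ gives $I_{\mu^*}(1,r)\le C$. The failure of a uniform bound for $a>1$
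is part (b) of the main theorem of \cite{Hed1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-means}]
Put $g:=\log\psi'(R\e^{\imag\theta})$ and $L:=L(R)$. Marshall's completion of
the square (see \cite{Hed1}) gives
\[
\re(tg)\le\frac{|g|^2}{k^2L}+\frac{k^2|t|^2L}4,
\]
and Theorem \ref{thm-main} yields the first bound. By \eqref{eq-ptwise} and the
Schwarz lemma in $\nu$, we have $|g|\le kL$. So for $k|t|\ge2$,
\[
\re(tg)\le\frac{2|g|}k+(k|t|-2)L\le\frac{|g|^2}{k^2L}+(k|t|-1)L,
\]
which gives the second bound.
\end{proof}

\end{document}
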